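\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{example}{Example}
\renewcommand{\theprop}{\arabic{section}.\Alph{prop}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Eta}{\mathrm H}
\newcommand{\cost}{\mathcal C}
\newcommand{\done}{\bar d_1}
\newcommand{\dtwo}{\bar d_2}
\DeclareMathOperator{\cum}{cum}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Three cumulants decide the distance between mixing point processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
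\maketitle

\begin{abstract}
Wasserstein metrics compare two point processes by coupling them and then matching their points. This paper determines the size of such distances for every pair of stationary point processes on $\RR^d$ whose counts have all moments and whose mixing coefficients decay faster than any power. Two such processes admit a stationary coupling and matching with a finite $p$-th moment if and only if the cumulants per unit volume of their point counts agree up to order $1+2\min(p,1)/d$. For $p\ge1$, the complete invariants are therefore three cumulants on the line, two in the plane, and the intensity alone in higher dimensions. We also find the exact order of the Schuhmacher--Xia distance $\dtwo$ between any two such processes of unit intensity in a growing window.
\end{abstract}

\section{Introduction}

Two kinds of metric compare point processes by matching their points. For finite patterns $\xi=\sum_{i\le k}\delta_{x_i}$ and $\eta=\sum_{j\le l}\delta_{y_j}$ with $k\le l$, in a space with metric $d_0\le1$, Schuhmacher and Xia (2008) refined the metric of Barbour and Brown (1992) to
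\[
 \done(\xi,\eta):=\frac1l\Bigl(\min_\pi\sum_{i=1}^k d_0(x_i,y_{\pi(i)})+l-k\Bigr),
\]
where $\pi$ runs over permutations of $\{1,\dots,l\}$ and $\done(0,0):=0$. The distance $\dtwo$ between two distributions is the minimum of $\EE\done$ over all couplings. For distributions $P,Q$ of stationary point processes on $\RR^d$, a \emph{stationary matching} is a point process $\mathcal M$ of pairs $(x,y)$, invariant in law under simultaneous shifts of both coordinates, whose two projections have distributions $P$ and $Q$. Put
\[
 \cost_p(P,Q):=\inf_{\mathcal M}\EE\int_{[0,1]^d\times\RR^d}|x-y|^p\,\mathcal M(dx,dy),\qquad 0<p<\infty .
\]
For $p\ge1$, $\cost_p^{1/p}$ is the extended metric $\mathsf W_p$ on which Erbar et al.\ (2023) base their theory of gradient flows for infinite particle systems.

Basic questions about both metrics have remained open. Stein's method bounds $\dtwo$ well when a process is locally almost Poisson (Chen and Xia, 2004; Schuhmacher and Xia, 2008). For a fixed cluster, Gibbs or determinantal model in a growing window, however, these general bounds do not tend to zero. Schuhmacher and Xia note that special arguments can do much better, and give one for the Bernoulli process on an interval.

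For $\cost_p$ the first question is when it is finite. Holroyd et al.\ (2009) showed that two \emph{independent} Poisson processes cannot be matched with a finite moment of order $d/2$ if $d\le2$. The distance from a lattice, where the coupling plays no role, is tied to hyperuniformity by Dereudre et al.\ (2024), Lachi\`eze-Rey and Yogeshwaran (2024), Butez et al.\ (2024), and Huesmann and Lebl\'e (2024). Klatt et al.\ (2025) and Lotz and Klatt (2026) give conditions under which a transport preserves the asymptotic variance. We know of no converse for $d\le2$ when this variance is positive, as it is for most models in spatial statistics. In that case the coupling must align the fluctuations of the two processes on all large scales at once.

The present article settles both questions for rapidly mixing processes, as defined in Section~2. The answer depends only on the \emph{cumulant densities}
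\begin{equation}\label{kappa}
 \kappa_k(P):=\lim_{n\to\infty}n^{-d}\cum_k\Xi([0,n]^d),\qquad \Xi\sim P,
\end{equation}
of which $\kappa_1$ is the intensity and $\kappa_2$ the asymptotic variance. Theorem~\ref{main} states that
\[
 \cost_p(P,Q)<\infty\quad\Longleftrightarrow\quad
 \kappa_k(P)=\kappa_k(Q)\ \text{ for all }k\le1+\frac{2\min(p,1)}d ,
\]
and Theorem~\ref{window} gives the order of $\dtwo$. Table~\ref{tab} summarizes the results. In the plane, intensity and asymptotic variance are the only obstructions. On the line there is exactly one more, which no second order statistic detects.

\begin{table}[h]
\centering
\begin{tabular}{|l||c|c|}\hline
 & $\cost_p<\infty$ exactly for & order of $\dtwo$\\ \hline
 $d=1$, $m=2$ & $p<1/2$ & $1/\sqrt n$\\
 $d=1$, $m=3$ & $p<1$ & $\sqrt{\ln n}/n$\\
 $d=2$, $m=2$ & $p<1$ & $\sqrt{\ln n}/n$\\
 all other cases & $p<\infty$ & $1/n$\\ \hline
\end{tabular}
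\caption{\small Two distinct rapidly mixing processes of intensity $1$, whose cumulant densities first differ at order $m\le\infty$. For $\dtwo$, the window $[0,n]^d$ is rescaled to the unit cube.}\label{tab}
\end{table}

The couplings are built in Section~3 in two steps. The first replaces a mixing field by an independent one, one site at a time. This is Lindeberg's method in lexicographic order (compare Dedecker, 1998), but each replacement is realized as a local rearrangement that conserves mass. The second step couples two independent fields along a velocity field given by a Hermite series, a device used for normal approximation by Bonis (2020). The result is a stationary relative of the approximation of Koml\'os et al.\ (1975), whose theorem we do not need. A similar interplay of order and dimension is known for additive functionals of conservative particle systems (Sethuraman and Xu, 1996).

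\section{Definitions and elementary properties}

Write $B_r:=[-r,r]^d$ and $V_r:=B_r\cap\ZZ^d$. We use $|\cdot|$ for Euclidean norms, $\|\cdot\|_p$ for $L^p$-norms of random variables, and $\cum$ for joint cumulants. The letter $\Lambda$ denotes a cube in $\ZZ^d$, of side $L$ unless stated otherwise, and $X(\Lambda):=\sum_{x\in\Lambda}X_x$. Constants $C,c>0$ may depend on the distributions and on fixed parameters, but not on sites or on the scales $n,L,r$. The strong mixing coefficient $\alpha(S,T)$ of two random elements is the supremum of $|\PP[E\cap E']-\PP[E]\PP[E']|$ over $E\in\sigma(S)$ and $E'\in\sigma(T)$.

\begin{defi}
A stationary point process $\Xi$ on $\RR^d$, or its distribution, is \emph{rapidly mixing} if, for every $q\ge1$,
\[
 0<\EE\,\Xi(B_1)^q<\infty\quad\text{and}\quad\alpha\bigl(\Xi|_{B_r},\Xi|_{B_{2r}^c}\bigr)=O(r^{-q})\quad(r\to\infty).
\]
A \emph{field} is a centred stationary family $X=(X_x)_{x\in\ZZ^d}$ with moments of all orders and with $\alpha(X|_{V_r},X|_{V_{4r}^c})=O(r^{-q})$ for every $q$.
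\end{defi}

Examples are given in Section~5. The three propositions of this section are proved in the appendix.

\begin{prop}\label{cumulants}
Let $X$ be a field and $k,q\ge1$.
\begin{enumerate}
\item If $\Psi$ is a function of $X|_{V_r^c}$ with $|\Psi|\le1$, or if $\Psi=X_y$ with $y\notin V_r$, then
\[
|\cum(X_0,X_{y_2},\dots,X_{y_k},\Psi)|\le Cr^{-q}\quad\text{for all }y_2,\dots,y_k\in\ZZ^d.
\]
\item The series $c_k(X):=\sum_{y_2,\dots,y_k}\cum(X_0,X_{y_2},\dots,X_{y_k})$ converges absolutely, and the terms with some $y_i\notin V_r$ have total modulus $O(r^{-q})$. Moreover,
\[
\cum_kX(\Lambda)=c_k(X)L^d+O(L^{d-1}),\qquad \|X(\Lambda)\|_q=O(L^{d/2}).
\]
\item If $d=1$ and $c_2(X)=0$, then $c_k(X)=0$ for all $k$.
\end{enumerate}
\end{prop}

For a rapidly mixing $\Xi\sim P$ and an integer $b\ge1$, let $N_x$ be the number of points in the \emph{cell} $b(x+[-\frac12,\frac12)^d)$. Then $X_x:=b^{-d/2}(N_x-\EE N_x)$ is a field, which we call the \emph{count field}. By part~(ii), the limits \eqref{kappa} exist along the integers, and
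\begin{equation}\label{scaling}
 c_k(X)=b^{d(1-k/2)}\kappa_k(P),\qquad k\ge2 .
\end{equation}

A \emph{flow} $F$ sends the amount $F_i(x)\in\RR$ from $x$ to $x+e_i$, for $x\in\ZZ^d$ and $1\le i\le d$. The net outflow at $x$ is $\dv F(x):=\sum_i(F_i(x)-F_i(x-e_i))$. For each $z\in\ZZ^d$ we fix a unit flow $\gamma^z$ from $z$ to $0$ along a shortest path, so that $\dv\gamma^z=\delta_z-\delta_0$.

\begin{defi}
For fields $X,Y$ and $p\ge1$, write $X\approx_pY$ if they can be realized together with a flow $F$ in such a way that $(X,Y,F)$ is stationary, $X-Y=\dv F$, and $\|F_i(0)\|_p<\infty$ for all $i$.
\end{defi}

\begin{prop}\label{flows}
The relation $\approx_p$ has the following properties.
\begin{enumerate}
\item It is an equivalence relation.
\item Suppose that for arbitrarily large cubes $\Lambda$ there are a coupling of $X|_\Lambda$ and $Y|_\Lambda$ and a random flow $F$ such that $\|F_i(x)\|_p\le C$ for all $i,x$, and
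\[
L^{-d}\sum_{x\in\Lambda}\PP[X_x-Y_x\ne\dv F(x)]\longrightarrow0\qquad(L\to\infty).
\]
Then $X\approx_pY$.
\item If $d\ge3$ or $c_2(X)=0$, then $X\approx_p0$ for every $p$.
\end{enumerate}
\end{prop}

The next proposition translates between flows and matchings. Arguments of this kind are familiar for perturbed lattices (Sodin and Tsirelson, 2006; Huesmann and Lebl\'e, 2024), and part~(ii) uses the hierarchical matching of Holroyd et al.\ (2009).

\begin{prop}\label{matchings}
Let $P,Q$ be rapidly mixing. A stationary matching can exist only if $\kappa_1(P)=\kappa_1(Q)$. Assume this equality, and let $X,X'$ be the count fields for a common $b$.
\begin{enumerate}
\item If $X\approx_{2p+1}X'$, then $\cost_p(P,Q)<\infty$.
\item If $\EE|X(\Lambda)-X'(\Lambda)|=O(L^{d-\beta})$ under some stationary coupling, then $\cost_p(P,Q)<\infty$ for $0<p<\beta$.
\item If $\cost_1(P,Q)<\infty$, then $X\approx_1X'$.
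\item If $d=1$ and $\cost_{1/2}(P,Q)<\infty$, then $\kappa_2(P)=\kappa_2(Q)$.
\end{enumerate}
\end{prop}

\section{Couplings of random fields}

Let $G$ denote a field of independent standard normal variables. We call a field \emph{smooth} if it has the form $Y=sG+A$, where $s>0$ and $A$ is an i.i.d.\ field that is independent of $G$ and takes finitely many values. Our first proposition removes the dependence, at the price of matching many cumulants.

\begin{prop}\label{lindeberg}
Let $X$ be a field, $Y$ a smooth field, $p\ge1$, and $M\ge24p$ an integer. If $c_k(X)=c_k(Y)$ for $k\le M$, then $X\approx_pY$.
\end{prop}

The second shows that for smooth fields most of these cumulants are irrelevant. Write $\hat\psi(\omega):=\sum_x\psi(x)e^{2\pi\mathrm i\omega\cdot x}$ and $\langle Y,\psi\rangle:=\sum_xY_x\psi(x)$.

\begin{prop}\label{spectral}
Let $Y,Y'$ be smooth fields with the same $s$, let $m\ge3$, and suppose that $c_k(Y)=c_k(Y')$ for $k<m$. Then there is a stationary coupling such that
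\begin{equation}\label{spec}
 \|\langle Y-Y',\psi\rangle\|_p^2\le C_p\int_{[-1/2,1/2]^d}|\omega|^{d(m-2)}|\hat\psi(\omega)|^2\,d\omega
\end{equation}
for all $p\ge2$ and all finitely supported $\psi$. If $d(m-1)>2$, then $Y\approx_pY'$ for every $p$.
\end{prop}

Together they give the statement that is used in Section~4.

\begin{cor}\label{reduction}
Fix $p\ge1$ and finitely many rapidly mixing processes, and let $b$ be large enough. Let each of $X,X'$ be one of their count fields or a multiple of $G$.
\begin{enumerate}
\item If $c_2(X)>0$, then $X\approx_pY$ for a smooth field $Y$ with $s^2=c_2(X)/2$, $c_2(Y)=c_2(X)$ and $c_3(Y)=c_3(X)$.
\item If $c_k(X)=c_k(X')$ for $k\le1+2/d$, then $X\approx_pX'$.
\item If $d=1$ and $c_2(X)=c_2(X')$, then $\EE|X(\Lambda)-X'(\Lambda)|\le C\sqrt{\ln(2L)}$ under some stationary coupling.
\end{enumerate}
\end{cor}

\begin{proof}[Proof of Proposition~\ref{lindeberg}]
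Take $X$ and $Y$ independent, fix a cube $\Lambda$, and let $\prec$ be the lexicographic order. For $x\in\Lambda$, define the random vector $Z^x\in\RR^\Lambda$ to be $X_y$ at sites $y\preceq x$ and $Y_y$ at sites $y\succ x$. Define $Z^{x-}$ in the same way, but with $Y_x$ at $x$. Let $r_x$ be the largest integer with $x+V_{r_x}\subset\Lambda$. For $1\le r\le r_x$, put
\[
 \pi_r(z):=\bigl(z|_{\Lambda\setminus(x+V_r)},\,z(x+V_r)\bigr).
\]
Thus $\pi_r$ records the configuration outside a box and the total mass inside it. We claim that the total variation distance between the two distributions satisfies
\begin{equation}\label{tv}
 d_{TV}\bigl(\pi_r(Z^x),\pi_r(Z^{x-})\bigr)\le Cr^{-dM/4}.
\end{equation}

\emph{Step 1: reduction of \eqref{tv} to moments.} Translate so that $x=0$, and let $V_r^-$ and $V_r^+$ consist of the sites of $V_r$ before and after $0$. With $\ell:=\lfloor r^{1/4}\rfloor$, set
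\[
 S:=X(V_\ell^-),\qquad U:=X(V_r^-\setminus V_\ell)+A(V_r^+),\qquad\zeta:=sG(V_r^+).
\]
The two vectors have the same restriction $R$ to $\Lambda\setminus V_r$. Their masses in $V_r$ are $W+U+\zeta$, with $W=X_0+S$ and $W=Y_0+S$ respectively. The normal variable $\zeta$ has variance at least $cr^d$ and is independent of $(R,U,S,X_0,Y_0)$. For measurable $h$ with $|h|\le1$, the function $\bar h(z,t):=\EE h(z,t+\zeta)$ therefore satisfies $|\partial_t^k\bar h|\le Cr^{-dk/2}$ for $k\le M$. Since $\|W\|_M\le C\ell^d$, Taylor's formula gives, in both cases,
\[
 \EE h(R,W+U+\zeta)=\sum_{k<M}\frac{\EE(W^k\Psi_k)}{k!}+O(r^{-dM/4}),\qquad
 \Psi_k:=\EE\bigl(\partial_t^k\bar h(R,U)\bigm|X\bigr).
\]
Each $\Psi_k$ is a function of $X|_{V_\ell^c}$ that is bounded by $C$. It remains to show that, for every such function $\Psi$ and every $q$,
\begin{equation}\label{moments}
 \EE\bigl((X_0+S)^k\Psi\bigr)-\EE\bigl((Y_0+S)^k\Psi\bigr)=O(\ell^{-q}),\qquad k<M.
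\end{equation}

\emph{Step 2: proof of \eqref{moments}.} The moment $\EE(W^k\Psi)$ is a fixed polynomial in the cumulants $\cum_jW$ and $\cum(W,\dots,W,\Psi)$ with $j\le k$ entries $W$. All of these are $O(\ell^{dk})$. It thus suffices to show that each of them differs between the two cases by $O(\ell^{-q})$ for every $q$.

By independence, adding $Y_0$ to $S$ does not change $\cum(S,\dots,S,\Psi)$. Adding $X_0$ produces $O(\ell^{dj})$ further cumulants that contain both $X_0$ and $\Psi$, and Proposition~\ref{cumulants}(i) applies to each of them.

Adding $Y_0$ increases $\cum_jS$ by $c_j(Y)$. Adding $X_0$ increases it by the sum of $\cum(X_{y_1},\dots,X_{y_j})$ over those tuples in $V_\ell^j$ whose lexicographic maximum is $0$. Every tuple in $(\ZZ^d)^j$ has exactly one translate with maximum $0$. By Proposition~\ref{cumulants}(ii) the sum is therefore $c_j(X)+O(\ell^{-q})$. This proves \eqref{moments}, and hence \eqref{tv}.

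\emph{Step 3: a single replacement.} Append to $\pi_1,\dots,\pi_{r_x}$ the restriction to $\Lambda\setminus(x+V_{r_x})$, under which the two distributions coincide. Each map in this list is a function of its predecessor. Hence one coupling of $Z^x$ and $Z^{x-}$ is maximal for all of them, as in Goldstein (1979). Indeed, remove from the two distributions maximal parts with equal images under the first map, and couple these parts so that the images agree. This does not alter the difference between the image measures under any later map, so we may continue with the remainders and the second map, and so on.

Under this coupling let $D^x:=Z^x-Z^{x-}$, extended by zero outside $\Lambda$. It vanishes outside $x+V_{r_x}$, and \eqref{tv} gives
\[
 \PP[D^x_{x+z}\ne0]\le C(1+|z|)^{-dM/4},\qquad \PP[D^x(\Lambda)\ne0]\le C(1+r_x)^{-dM/4}.
\]
As $\|D^x_y\|_{2p}\le C$ and $dM/(8p)\ge d+2$, the Cauchy--Schwarz inequality yields
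\[
 \|D^x_{x+z}\|_p\le C(1+|z|)^{-d-2}.
\]

\emph{Step 4: summation.} Glue these couplings along the order of $\Lambda$. This couples $X|_\Lambda$ and $Y|_\Lambda$ so that $X-Y=\sum_{x\in\Lambda}D^x$. Define
\[
 F:=\sum_{x\in\Lambda}\sum_zD^x_{x+z}\,\gamma^z(\cdot-x).
\]
A given edge is used by at most $d|z|$ translates of $\gamma^z$, so that
\[
\|F_i(y)\|_p\le C\sum_z|z|(1+|z|)^{-d-2}\le C.
\]
Moreover, $X_x-Y_x-\dv F(x)=D^x(\Lambda)$ for $x\in\Lambda$. Proposition~\ref{flows}(ii) completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{spectral}]
By scaling, let $s=1$. We first work on the torus $\mathbb T:=(\ZZ/n\ZZ)^d$ with $n=2^J$.

\emph{Step 1: interpolation.} Let $\nu,\nu'$ be the one-site distributions of the finitely valued parts of $Y,Y'$. For $\theta\in[0,1]$, let $Z^\theta:=G+A^\theta$, where $A^\theta$ is i.i.d.\ with distribution $(1-\theta)\nu+\theta\nu'$ and independent of $G$. For bounded $f$ on $\RR^{\mathbb T}$, the product rule gives
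\begin{equation}\label{product}
 \frac d{d\theta}\EE f(Z^\theta)=\sum_x\EE\int f\bigl(Z^\theta+(a-A_x^\theta)\delta_x\bigr)\,(\nu'-\nu)(da).
\end{equation}
Let $f\in C_c^\infty$. Its convolution with the Gaussian distribution is entire, so conditionally on $A^\theta$ we may expand in powers of $a-A^\theta_x$. The moments of $\nu$ and $\nu'$ of order less than $m$ agree, and hence
\begin{equation}\label{series}
 \frac d{d\theta}\EE f(Z^\theta)=\sum_{k\ge m}\frac1{k!}\EE\langle\nabla^kf(Z^\theta),\tau_k\rangle,\qquad
 \tau_k:=\sum_xw_k(x)\,\delta_x^{\otimes k},
\end{equation}
where $w_k(x):=\int(a-A_x^\theta)^k(\nu'-\nu)(da)$. We have $|w_k(x)|\le C^k$. Here and below, $C$ does not depend on $k$, $\theta$ or $\psi$.

\emph{Step 2: moving the highest frequency to the first factor.} The frequencies of $\mathbb T$ are the points $\omega\in n^{-1}\ZZ^d\cap(-\frac12,\frac12]^d$. For $0\le j\le J$, let $\Gamma_j$ be the orthogonal projection of $\RR^{\mathbb T}$ onto the frequencies with $\max_i|\omega_i|<2^{-j}$. Thus $\Gamma_0=I$. Put $\Gamma_{J+1}:=0$ and $\Delta_j:=\Gamma_j-\Gamma_{j+1}$. The kernel of $\Gamma_j$ satisfies
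\begin{equation}\label{kernel}
 |\Gamma_j(x,y)|\le\Gamma_j(x,x)=\sum_{y'}\Gamma_j(x,y')^2=:\varrho_j\le\min(1,2^{d(1-j)}).
\end{equation}
Let $\chi(j_1,\dots,j_k):=1/l$ if $j_1$ is one of exactly $l$ minimal entries, and $\chi:=0$ if $j_1$ is not minimal. Define
\[
 \tilde\tau_k:=\sum_{j_1,\dots,j_k}\chi(j_1,\dots,j_k)\,(\Delta_{j_1}\otimes\dots\otimes\Delta_{j_k})\tau_k .
\]
The corresponding weights for the $k$ positions add up to $1$. As $\nabla^kf$ and $\tau_k$ are symmetric, it follows that $\langle\nabla^kf,\tau_k\rangle=k\langle\nabla^kf,\tilde\tau_k\rangle$.

Let $u_k(\psi)$ be the tensor of order $k-1$ obtained by contracting the first factor of $\tilde\tau_k$ with $\psi\in\RR^{\mathbb T}$. Split it into orthogonal pieces according to the minimum $j$ of $(j_2,\dots,j_k)$ and the multiplicity $l$ of this minimum. The piece $(j,l)$ is the orthogonal projection of
\[
 \sum_xg(x)\,\delta_x^{\otimes(k-1)},\qquad g:=w_k\cdot\Bigl((I-\Gamma_j)\psi+\frac{\Delta_j\psi}{l+1}\Bigr),
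\]
onto a subspace of the range of $\Gamma_j^{\otimes(k-1)}$. By \eqref{kernel}, Schur's test and $k\ge m\ge3$, its squared norm is at most
\[
 \sum_{x,y}g(x)g(y)\Gamma_j(x,y)^{k-1}\le\varrho_j^{k-2}|g|^2\le C^{2k}\varrho_j^{m-2}|(I-\Gamma_{j+1})\psi|^2 .
\]
Summing over $l$ and $j$, and using Parseval's identity, we obtain
\begin{equation}\label{ubound}
 |u_k(\psi)|\le C^k\mathcal N_n(\psi),\qquad
 \mathcal N_n(\psi)^2:=n^{-d}\sum_\omega(|\omega|+1/n)^{d(m-2)}|\hat\psi(\omega)|^2 .
\end{equation}

\emph{Step 3: the velocity field.} For a tensor $u$ of order $k-1$, let $\mathcal H(u)$ be the Hermite (Wick) polynomial $\sum u(x_2,\dots,x_k)\,{:}G_{x_2}\cdots G_{x_k}{:}$. For deterministic $u$ and $p\ge2$, hypercontractivity gives
\[
\|\mathcal H(u)\|_p\le(p-1)^{(k-1)/2}\sqrt{(k-1)!}\,|u|
\]
(Janson, 1997, Chapter~5). Define a random vector $U^\theta$ by
\[
 \langle U^\theta,\psi\rangle:=\sum_{k\ge m}\frac{\mathcal H(u_k(\psi))}{(k-1)!}.
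\]
Conditioning on $A^\theta$ and applying \eqref{ubound}, we find $\|\langle U^\theta,\psi\rangle\|_p\le C_p\mathcal N_n(\psi)$. Gaussian integration by parts in the last $k-1$ factors turns \eqref{series} into
\[
 \frac d{d\theta}\EE f(Z^\theta)=\EE\langle\nabla f(Z^\theta),v_\theta(Z^\theta)\rangle,\qquad v_\theta(z):=\EE(U^\theta\mid Z^\theta=z).
\]
Since $A^\theta$ takes finitely many values, $v_\theta(z)$ can be chosen jointly measurable. The distributions of $Z^\theta$ thus form a weakly continuous solution of the continuity equation with a square integrable velocity. By the superposition principle (Ambrosio et al., 2008, Theorem~8.2.1), such a solution is the family of marginals of a random absolutely continuous curve $(z_\theta)$ with $\dot z_\theta=v_\theta(z_\theta)$. Its endpoints couple $Y$ and $Y'$ on $\mathbb T$, and
\[
 \|\langle z_1-z_0,\psi\rangle\|_p\le\int_0^1\|\langle U^\theta,\psi\rangle\|_p\,d\theta\le C_p\mathcal N_n(\psi).
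\]
Shift this coupling by a uniform element of $\mathbb T$, extend it periodically, and take a subsequential weak limit as $n\to\infty$. Fatou's lemma gives \eqref{spec}.

\emph{Step 4: the flow.} By \eqref{spec} and the density of trigonometric polynomials, $\hat\psi\mapsto\langle Y-Y',\psi\rangle$ extends to a bounded linear map from $L^2(|\omega|^{d(m-2)}d\omega)$ to $L^p$ that commutes with translations. Put $\beta_i(\omega):=1-e^{-2\pi\mathrm i\omega_i}$. The function
\[
e^{2\pi\mathrm i\omega\cdot x}\,\overline{\beta_i(\omega)}\Big/\sum_l|\beta_l(\omega)|^2
\]
is $O(1/|\omega|)$, so it belongs to this space if $d(m-1)>2$. Let $F_i(x)$ be the real part of its image. Then $(Y,Y',F)$ is stationary, and $\dv F(x)$ is the image of $e^{2\pi\mathrm i\omega\cdot x}$, which is $Y_x-Y'_x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{reduction}]
(i) Let $M:=\lceil24p\rceil$ and $s^2:=c_2(X)/2$. By Proposition~\ref{lindeberg}, we only need a finitely supported distribution whose first $M$ cumulants are $0,s^2,c_3(X),\dots,c_M(X)$. Gauss quadrature provides $M+1$ nodes with strictly positive weights that reproduce the first $M$ moments of $N(0,s^2)$. This settles the case of a multiple of $G$. For a count field, \eqref{scaling} shows that the required moments tend to the normal ones as $b\to\infty$. The weights on the same nodes that produce them solve a Vandermonde system, and so are positive for large $b$.

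(ii) If $d\ge3$ or $c_2(X)=0$, use Proposition~\ref{flows}(iii). Otherwise combine (i) with Proposition~\ref{spectral}, taking $m=4$ for $d=1$ and $m=3$ for $d=2$.

(iii) If $X\approx_1Y$ on the line, then $\EE|X(\Lambda)-Y(\Lambda)|\le C$ by telescoping. By Proposition~\ref{flows}(iii), part~(i), and the gluing of stationary couplings, it is therefore enough to treat smooth fields with the same $s$. For these, apply \eqref{spec} with $m=3$ and $\psi=\mathbf 1_\Lambda$, and note that $\int|\omega|\min(L,1/|\omega|)^2d\omega\le C\ln(2L)$.
\end{proof}

\section{Sharp distance estimates}

\subsection{Stationary matchings}

\begin{thm}\label{main}
Let $P$ and $Q$ be rapidly mixing on $\RR^d$, and let $0<p<\infty$. Then $\cost_p(P,Q)<\infty$ if and only if $\kappa_k(P)=\kappa_k(Q)$ for all integers $1\le k\le1+2\min(p,1)/d$.
\end{thm}

In particular, if $\mathsf W_1(P,Q)$ is finite, then so is $\mathsf W_p(P,Q)$ for every $p<\infty$.

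\begin{proof}
\emph{Sufficiency.} If $p\ge1$ or $d\ge3$, apply Corollary~\ref{reduction}(ii) with exponent $2p+1$, and then Proposition~\ref{matchings}(i). If $p<d/2$, take the count fields independent and use Propositions~\ref{cumulants}(ii) and~\ref{matchings}(ii) with $\beta=d/2$. There remains the case $d=1$, $1/2\le p<1$, in which the variances are assumed equal. Here Corollary~\ref{reduction}(iii) allows any $\beta<1$ in Proposition~\ref{matchings}(ii).

\emph{Necessity.} Proposition~\ref{matchings} gives the equality of the intensities and settles the case $p<1$. Let $p\ge1$, and suppose that the cumulant densities first differ at an order $m$ with $2\le m\le1+2/d$. If $m=3$, the common variance is positive by Proposition~\ref{cumulants}(iii). Propositions~\ref{matchings}(iii) and~\ref{flows} and Corollary~\ref{reduction}(i) thus provide i.i.d.\ fields $Y\approx_1Y'$, each smooth or zero, whose cumulants first differ at order $m$. Write $Y-Y'=\dv F$.

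Fix a nonzero $\varphi\ge0$ in $C_c^\infty(\RR^d)$, and put $\varphi_L(x):=\varphi(x/L)$. We claim that
\begin{equation}\label{small}
 \EE|\langle Y-Y',\varphi_L\rangle|=\EE\Bigl|\sum_{i,x}F_i(x)\bigl(\varphi_L(x+e_i)-\varphi_L(x)\bigr)\Bigr|=o(L^{d-1}).
\end{equation}
Given $\varepsilon>0$, the mean ergodic theorem for the shift by $e_i$ lets us write
\[
F_i(x)=F^{(1)}(x)+\bigl(F^{(2)}(x+e_i)-F^{(2)}(x)\bigr)+F^{(3)}(x)
\]
with stationary integrable terms, where $F^{(1)}$ is constant in direction $e_i$ and $\EE|F^{(3)}(0)|\le\varepsilon$. The first term contributes zero by telescoping. The second contributes $O(L^{d-2})$ after a summation by parts, and the third at most $C\varepsilon L^{d-1}$. This proves \eqref{small}.

On the other hand, independence gives
\[
 \log\EE\exp\bigl(\mathrm iL^{-d/2}\langle Y,\varphi_L\rangle\bigr)=\sum_{k=2}^m\frac{\mathrm i^kc_k(Y)}{k!}L^{-dk/2}\sum_x\varphi_L(x)^k+O(L^{d-d(m+1)/2}),
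\]
and likewise for $Y'$. The two characteristic functions therefore differ by at least $cL^{d-dm/2}$ for large $L$. By \eqref{small} they differ by $o(L^{d/2-1})$. This forces $d(m-1)>2$, a contradiction.
\end{proof}

\begin{rem}
The matching that we construct depends on $p$, and we do not know the best possible tail of its length. Some decay of dependence is needed for the variance to be decisive: Huesmann and Lebl\'e (2024, Theorem~2) construct a planar process with asymptotic variance zero whose $\mathsf W_1$-distance from the lattice is infinite.
\end{rem}

\subsection{The metric $\dtwo$ in a growing window}

Equip $[0,1]^d$ with $d_0(x,y)=|x-y|\wedge1$. For an integer $n\ge1$ and $\Xi\sim P$, let $\Xi_n$ consist of the points $x/n$, where $x$ runs over the points of $\Xi$ in $[0,n]^d$, and let $P_n$ be its distribution. Put $a_n:=\EE\done(\Pi_n,\Pi_n')$ for independent Poisson processes $\Pi,\Pi'$ of intensity $1$.

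\begin{thm}\label{window}
Let $P\ne Q$ be rapidly mixing with intensity $1$, and let $n\to\infty$.
\begin{enumerate}
\item If $d\le2$ and $\kappa_2(P)\ne\kappa_2(Q)$, then
\[
 \dtwo(P_n,Q_n)\sim\frac{\bigl|\sqrt{\kappa_2(P)}-\sqrt{\kappa_2(Q)}\bigr|}{\sqrt2}\;a_n ,
\]
where $a_n\asymp1/\sqrt n$ for $d=1$ and $a_n\asymp\sqrt{\ln n}/n$ for $d=2$.
\item If $d=1$, $\kappa_2(P)=\kappa_2(Q)$ and $\kappa_3(P)\ne\kappa_3(Q)$, then $\dtwo(P_n,Q_n)\asymp\sqrt{\ln n}/n$.
\item In all other cases, $\dtwo(P_n,Q_n)\asymp1/n$.
\end{enumerate}
The constants implied in (ii) and (iii) depend on $P$ and $Q$.
\end{thm}

\begin{proof}
For a signed measure $\mu$, let $[\mu]_n$ be the supremum of $\int_{[0,n]^d}g\,d\mu$ over all $g$ with $|g|\le1$ and $|g(x)-g(y)|\le d_0(x/n,y/n)$. For two random signed measures, let $K_n(\mu,\mu')$ be the infimum of $\EE[\mu-\mu']_n$ over all couplings. By gluing, $K_n$ satisfies the triangle inequality.

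Let $\Xi\sim P$ and $\Eta\sim Q$, and let $T$ be the larger of their counts in the window. Kantorovich duality, with an extra point at distance $1$ from the window, gives $[\Xi-\Eta]_n=T\done(\Xi_n,\Eta_n)$. Under any coupling we have $\EE(T-n^d)^4\le Cn^{2d}$. Distinguishing whether or not $|T-n^d|\le n^{3d/4}$, we obtain
\begin{equation}\label{normalize}
 \bigl|\EE[\Xi-\Eta]_n-n^d\,\EE\done(\Xi_n,\Eta_n)\bigr|\le n^{3d/4}\,\EE\done(\Xi_n,\Eta_n)+Cn^{-d/4}.
\end{equation}
Hence $n^d\dtwo(P_n,Q_n)=(1+o(1))K_n(\Xi,\Eta)+o(1)$.

Fix $b$ as in Corollary~\ref{reduction}, for $p=1$ and the processes $\Xi,\Eta,\Pi$. Identify a field $Z$ with the measure $b^{d/2}\sum_xZ_x\delta_{bx}$. Moving a point to the centre of its cell changes $[\cdot]_n$ by $O(1/n)$ if the cell lies in the window, and by $O(1)$ if it meets the boundary. The count fields therefore satisfy
\[
K_n(\Xi,\Eta)=K_n(X,X')+O(n^{d-1}).
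\]
Summation by parts, with the same distinction between inner and boundary edges, shows that
\begin{equation}\label{cheap}
 Z\approx_1Z'\quad\Longrightarrow\quad K_n(Z,Z')=O(n^{d-1}).
\end{equation}
For $d=1$ it also shows that
\begin{equation}\label{line}
 \EE[Z-Z']_n\le C\max_{0\le l\le n}\EE|(Z-Z')(\{0,\dots,l\})| .
\end{equation}

\emph{Statement (i).} Let $\sigma^2,\sigma'^2$ be the two asymptotic variances. Put $\epsilon_n:=\sqrt{\ln n}$ if $d=1$ and $\epsilon_n:=n$ if $d=2$. Corollary~\ref{reduction}, \eqref{cheap} and \eqref{line} give $K_n(X,\sigma G)=O(\epsilon_n)$, and likewise for the other two count fields. Furthermore,
\[
K_n(\sigma G,\sigma'G)=|\sigma-\sigma'|\,\EE[G]_n,
\]
where the upper bound comes from using the same $G$ twice and the lower bound from the triangle inequality for $[\cdot]_n$. Coupling $\Pi$ and $\Pi'$ with independent copies of $G$, we conclude that
\[
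 K_n(\Xi,\Eta)=|\sigma-\sigma'|\,\EE[G]_n+O(\epsilon_n),\qquad \EE[\Pi-\Pi']_n=\sqrt2\,\EE[G]_n+O(\epsilon_n).
\]
If $d=1$, then $\EE[G]_n\asymp\sqrt n$, by \eqref{line} and the choice $g=\pm1$. If $d=2$, we use that the optimal matching of two independent sets of $N$ uniform points in the unit square has mean total length $\asymp\sqrt{N\ln N}$ (Ajtai et al., 1984; Bobkov and Ledoux, 2021). Discarding surplus Poisson points costs $O(n)$ on average, so $\EE[\Pi-\Pi']_n\asymp n\sqrt{\ln n}$. In both cases $\epsilon_n$ is negligible, and \eqref{normalize} yields the statement.

\emph{Statement (iii).} The upper bound follows from Corollary~\ref{reduction}(ii) and \eqref{cheap}. As $P\ne Q$, their Laplace functionals differ at some Lipschitz function $\varphi\ge0$ with support in a box $B_R$. Let
\[
 f(\xi):=\int_{[R,n-R]^d}\exp\Bigl(-\int\varphi(y-z)\,\xi(dy)\Bigr)dz .
\]
Adding a point changes $f$ by at most $C$, and moving a point from $x$ to $y$ changes it by at most $C(|x-y|\wedge1)$. Hence $|f(\xi)-f(\eta)|\le Cn[\xi-\eta]_n$. Since $|\EE f(\Xi)-\EE f(\Eta)|\ge cn^d$, we get $K_n(\Xi,\Eta)\ge cn^{d-1}$.

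\emph{Statement (ii).} The upper bound follows from Corollary~\ref{reduction}(iii) and \eqref{line}. For the lower bound, Proposition~\ref{cumulants}(iii), Corollary~\ref{reduction}(i) and \eqref{cheap} reduce the task to proving $K_n(Y,Y')\ge c\sqrt{\ln n}$ for smooth fields with the same $s$, the same variance, and $\beta:=c_3(Y')-c_3(Y)\ne0$. By scaling we may take the variance to be $1$. We use a multiscale test function in the spirit of Ajtai et al.\ (1984).

Let $L=4^J$ be maximal with $bL\le n$, and put $\varepsilon:=J^{-1/2}$. Below, $I$ and $I'$ run over the dyadic subintervals of $[0,L]$ of length $|I|>2^J$, which form $J$ levels. Let $h_I$ be $1$ on the left half of $I$, $-1$ on its right half, and $0$ elsewhere. Then $t_I(x):=|I|^{-1}\int_0^xh_I$ is a tent of height $1/2$. For $z=(z_x)_{0<x<L}$ define
\[
 \phi_I:=|I|^{-1/2}\sum_xt_I(x)z_x,\qquad m_I:=\varepsilon\sum_{I'\supsetneq I}h_{I'}(I)\cos\phi_{I'},
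\]
where $h_{I'}(I)$ is the constant value of $h_{I'}$ on the interior of $I$, and
\[
 g_I:=\cos m_I\,\sin\phi_I,\qquad f(z):=\varepsilon\sum_I|I|^{3/2}g_I .
\]

We first bound the Lipschitz constant of $f$. Regarding $f$ as a function of the $\phi_I$, and using $\sum_{I'\subsetneq I}|I'|^{3/2}\le C|I|^{3/2}$, we have
\[
 \partial f/\partial\phi_I=|I|^{3/2}\bigl(\varepsilon\cos m_I\cos\phi_I+O(\varepsilon^2)\bigr).
\]
Thus $x\mapsto\partial f/\partial z_x$ extends to a piecewise linear function that vanishes at $0$ and $L$. Its slope at a non-integer point $y$ is
\[
 \sum_{I\ni y}\cos m_I\cdot\varepsilon h_I(y)\cos\phi_I+O(\varepsilon^2J).
\]
Along the chain of intervals containing $y$, the factors $\varepsilon h_I(y)\cos\phi_I$ are the successive increments of $m_I$. Each summand is therefore an increment of $\sin m_I$, up to $O(\varepsilon^2)$. The sum telescopes, and the slope is bounded by $C$, uniformly in $z$. It follows that
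\begin{equation}\label{lip}
 |f(z)-f(z')|\le Cn[z-z']_n .
\end{equation}

We next compare expectations. Write $\partial_x:=\partial/\partial z_x$ and fix $I$. Let $\ell_x$ be the length of the smallest $I'\supseteq I$ with $t_{I'}(x)\ne0$. Then $|\partial_x\phi_I|\le\ell_x^{-1/2}$ and $|\partial_x^km_I|\le C\varepsilon\ell_x^{-k/2}$ for $1\le k\le4$, so that
\[
 \partial_x^3g_I=-|I|^{-3/2}t_I(x)^3\cos m_I\cos\phi_I+O(\varepsilon\ell_x^{-3/2}),\qquad|\partial_x^4g_I|\le C\ell_x^{-2}.
\]
Moreover, $\sum_x\ell_x^{-k/2}\le C|I|^{1-k/2}$ for $k=3,4$, and $\sum_xt_I(x)^3=|I|/32+O(1)$. Interpolate between $Y$ and $Y'$ by $Z^\theta=sG+A^\theta$ as before. Formula \eqref{product} and a third order Taylor expansion give
\[
 \frac d{d\theta}\EE g_I(Z^\theta)=\frac\beta6\sum_x\EE\,\partial_x^3g_I(Z^\theta)+O(|I|^{-1})
 =|I|^{-1/2}\Bigl(-\frac\beta{192}\,\EE(\cos m_I\cos\phi_I)+o(1)\Bigr),
\]
uniformly in $I$ and $\theta$ as $n\to\infty$.

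Now $\cos m_I\cos\phi_I\ge1-(m_I^2+\phi_I^2)/2$ and $\EE\phi_I^2\le1/4$. On each level, the orthogonality of the $h_{I'}$ gives $\sum_I|I|m_I^2\le\varepsilon^2JL=L$. Hence $\sum_I|I|\,\EE(\cos m_I\cos\phi_I)\ge3L/8$ on each level. Summing over the levels and integrating over $\theta$, we obtain
\[
|\EE f(Y')-\EE f(Y)|\ge c\,\varepsilon JL\ge cn\sqrt{\ln n}
\]
for large $n$. Together with \eqref{lip}, this is the required bound.
\end{proof}

\section{Applications to standard models}

A Poisson cluster process is rapidly mixing if the size and the radius of a cluster have all moments, because the probability that some cluster meets both $B_r$ and $B_{2r}^c$ then decays faster than any power. Processes with a finite range of dependence and all moments, such as the Mat\'ern hard core processes of types I and II, are clearly included. So are stationary determinantal processes whose Hermitian kernel decays faster than any power, since their mixing coefficient for two disjoint sets is at most the modulus of the covariance of the two counts (Poinas et al., 2019).

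A Poisson process of intensity $\lambda$ has $\kappa_k=\lambda$ for all $k$. Theorem~\ref{main} thus identifies the rapidly mixing processes that can be obtained from it by a stationary displacement of its points.

\begin{cor}
Let $P$ be rapidly mixing with intensity $\lambda$, and let $1\le p<\infty$. Then $P$ is at finite $\mathsf W_p$-distance from the Poisson process of intensity $\lambda$ if and only if $d\ge3$, or $d=2$ and $\kappa_2(P)=\lambda$, or $d=1$ and $\kappa_2(P)=\kappa_3(P)=\lambda$.
\end{cor}

For a simple planar process with pair correlation function $g$, the condition reads $\int(g-1)=0$. For $p=2$, finiteness of this distance is the hypothesis under which Erbar et al.\ (2023) prove that independent Brownian particles started from $P$ converge to the Poisson process in specific relative entropy.

\begin{example}
The planar determinantal process with kernel $\frac12e^{-\pi|x-y|^2/2}$ has $\kappa_1=1/2$ and $\kappa_2=1/4$. Doubling each of its points gives $\kappa_1=\kappa_2=1$. For any $p<\infty$, the points of a unit Poisson process can therefore be grouped into pairs and moved, with a finite $p$-th moment, so that each pair lands on one point of this determinantal process. No such construction with $p\ge1$ exists for a rapidly mixing target process with $\kappa_2\ne1/4$.
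\end{example}

\begin{example}
A Poisson cluster process with parent intensity $\lambda_0$ and cluster size $S$ has $\kappa_k=\lambda_0\EE S^k$. Let $P$ consist of bounded clusters of two points at rate $1/2$. Let $Q$ consist of single points at rate $1/2$ and bounded clusters of three points at rate $1/6$. Their first three cumulant densities are $(1,2,4)$ and $(1,2,5)$. In the plane, $\cost_p(P,Q)$ is finite for every $p$, and $\dtwo(P_n,Q_n)\asymp1/n$. On the line, every stationary matching has infinite mean length, and $\dtwo(P_n,Q_n)\asymp\sqrt{\ln n}/n$.
\end{example}

\section*{Appendix: proofs of the elementary properties}

\begin{proof}[Proof of Proposition~\ref{cumulants}]
(i) We may assume that $r\ge4^k$. One of the $k$ shells $V_{4t}\setminus V_t$, where $t=4^{-j}r$ and $1\le j\le k$, contains none of $y_2,\dots,y_k$. It splits the variables into an inner group containing $X_0$ and an outer group containing $\Psi$. The cumulant is a polynomial in the mixed moments, and it vanishes if each of these is replaced by the product of its inner and outer parts. By Davydov's inequality $|\mathrm{Cov}(S,T)|\le8\alpha(S,T)^{1/2}\|S\|_4\|T\|_4$, each replacement causes an error of $O(r^{-q})$.

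(ii) By (i), each term of the series is $O((1+\max_i|y_i|)^{-q})$ for every $q$, which gives the first assertion. Expand $\cum_kX(\Lambda)$ and fix the first site. If it is at distance $r$ from $\Lambda^c$, the sum over the other sites is $c_k(X)+O(r^{-2})$. This yields the formula for the cumulants. The moment bound follows from it because $X$ is centred.

(iii) Otherwise let $k\ge3$ be minimal with $c_k(X)\ne0$, and put $W:=L^{-1/k}X(\Lambda)$. By (ii), the $k$-th cumulant of $W$ tends to $c_k(X)$ and all other cumulants tend to zero. So all moments of $W$ are bounded, $\EE W^2\to0$, and $\EE W^k\to c_k(X)$. This contradicts $|\EE W^k|\le\|W\|_2\|W^{k-1}\|_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{flows}]
(i) Two stationary couplings that share a field can be glued by making them conditionally independent given that field. The result is stationary, and the flows add.

(ii) Extend the two fields by zero outside $\Lambda$, and move the origin to a uniform site of $\Lambda$. The distributions of the resulting triples are tight in the product topology. Any limit point is stationary, has the correct marginals, and satisfies the $L^p$-bound. It gives probability one to the closed event $\{X_0-Y_0=\dv F(0)\}$.

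(iii) Let $p\ge2$. If $d=1$, all cumulants of $X(\Lambda)$ are bounded by Proposition~\ref{cumulants}, so (ii) applies with the partial sums of $X$ as the flow. If $d\ge2$, there is a $\delta>0$ with
\[
\|X(\Lambda)\|_p\le CL^{d-1-\delta}.
\]
For $d\ge3$ this is Proposition~\ref{cumulants}(ii). For $d=2$ it follows by interpolating between $\|X(\Lambda)\|_2=O(L^{1/2})$ and $\|X(\Lambda)\|_{2p}=O(L)$.

A function $u$ with sum zero on a cube of side $l$ is the divergence of a flow inside that cube which is bounded by $2l\max|u|$. To see this, average $u$ over one coordinate after another, and take partial sums of the successive differences along the corresponding lines. On a cube of side $2^J$, let $X^j$ be obtained by averaging $X$ over the dyadic subcubes of side $2^j$. Then $X^j-X^{j+1}$ is the divergence of a flow with $L^p$-norms $O(2^{-j\delta})$. On the cube, the constant $X^J$ is the divergence of a linear flow with $L^p$-norms $O(2^{-J\delta})$. Add these flows and apply (ii).
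\end{proof}

\begin{proof}[Proof of Proposition~\ref{matchings}]
Let $N,N'$ be the cell counts. Given a stationary matching, let $T(x,y)$ be the number of pairs with first point in cell $x$ and second point in cell $y$. Then $\EE N_0=\sum_z\EE T(0,z)=\sum_z\EE T(-z,0)=\EE N_0'$, so the intensities agree. A finite cost of order $p$ means that $\sum_z|z|^p\,\EE T(0,z)<\infty$.

(iii) The flow $-\sum_{x,z}T(x,x+z)\gamma^z(\cdot-x)$ is stationary and integrable, and its divergence is $N-N'$.

(iv) By dominated convergence,
\[
\EE|N(\Lambda)-N'(\Lambda)|\le2\sum_z(|z|\wedge L)\,\EE T(0,z)=o(\sqrt L).
\]
The $L^4$-norm of $N(\Lambda)-N'(\Lambda)$ is $O(\sqrt L)$, so its $L^2$-norm is $o(\sqrt L)$. Hence the asymptotic variances agree.

For (i) and (ii), sample the two point processes conditionally on their coupled counts. Independently, take a stationary nested sequence of partitions of $\ZZ^d$ into cubes of sides $1,2,4,\dots$, by choosing each grouping uniformly from the $2^d$ possibilities. All choices of points below are made uniformly at random. The resulting matching is invariant in law under $b\ZZ^d$, and a final uniform shift in $[0,b)^d$ makes it stationary without changing $P$ or $Q$.

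(ii) For $j=0,1,\dots$, match as many of the remaining points as possible within each cube of side $2^j$. After stage $j$, the mean number of unmatched points per cell is $O(2^{-j\beta})$. So every point is eventually matched, and the cost is at most $C\sum_j2^{j(p-\beta)}$.

(i) Let $q:=2p+1$ and $N-N'=\dv F$ with $F_i(0)\in L^q$. We may assume that $F$ is integer valued. Indeed, by the integrality theorem for network flows, $F$ can be rounded by at most $1$ on every edge that meets a given cube, without changing its divergence in that cube. The limit taken in the proof of Proposition~\ref{flows}(ii) then gives a stationary integer flow.

Call a cube $\Lambda$ of the nested partitions \emph{bad} if the sum of $|F|$ over the edges leaving it exceeds $N(\Lambda)$. This sum has $L^q$-norm $O(L^{d-1})$, while $\EE N(\Lambda)=cL^d$ and $\|N(\Lambda)-\EE N(\Lambda)\|_{2q}=O(L^{d/2})$. By Markov's inequality, a cube of side $L$ is bad with probability $O(L^{-q})$.

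For each site $x$, take the largest cube containing $x$ that has a bad child, or $\{x\}$ if there is none. By the Borel--Cantelli lemma this is well defined. These cubes partition $\ZZ^d$, and by maximality none of them is bad. Their side $\ell(x)$ satisfies $\PP[\ell(0)=2^j]\le C2^{-jq}$, so that $\EE\,\ell(0)^{2p}<\infty$.

Whenever the net flow from a cube $\Lambda$ of this partition to an adjacent cube $\Lambda'$ is $k>0$, match $k$ points of the first process in $\Lambda$ with $k$ points of the second process in $\Lambda'$. As $\Lambda$ is not bad, its total outflow is at most $N(\Lambda)$, and
\[
 N'(\Lambda)-\text{inflow}=N(\Lambda)-\text{outflow}\ge0 .
\]
So enough points are available, and the remaining ones can be matched within their cubes. A pair that joins the cells $x$ and $y$ has length at most $C(\ell(x)+\ell(y))$. By stationarity, the cost is at most $C\,\EE\bigl((N_0+N_0')\ell(0)^p\bigr)$, which is finite by the Cauchy--Schwarz inequality.
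\end{proof}

\section*{References}
\begingroup\small
\setlength{\parindent}{-1.5em}\setlength{\leftskip}{1.5em}\setlength{\parskip}{2pt}
\hspace*{-1.5em}Ajtai, M., Koml\'os, J. and Tusn\'ady, G. (1984). On optimal matchings. \emph{Combinatorica} 4, 259--264.

Ambrosio, L., Gigli, N. and Savar\'e, G. (2008). \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd edn. Birkh\"auser.

Barbour, A. D. and Brown, T. C. (1992). Stein's method and point process approximation. \emph{Stochastic Process. Appl.} 43, 9--31.

Bobkov, S. G. and Ledoux, M. (2021). A simple Fourier analytic proof of the AKT optimal matching theorem. \emph{Ann. Appl. Probab.} 31, 2567--2584.

Bonis, T. (2020). Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields} 178, 827--860.

Butez, R., Dallaporta, S. and Garc\'ia-Zelada, D. (2024). On the Wasserstein distance between a hyperuniform point process and its mean. arXiv:2404.09549.

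Chen, L. H. Y. and Xia, A. (2004). Stein's method, Palm theory and Poisson process approximation. \emph{Ann. Probab.} 32, 2545--2569.

Dedecker, J. (1998). A central limit theorem for stationary random fields. \emph{Probab. Theory Related Fields} 110, 397--426.

Dereudre, D., Flimmel, D., Huesmann, M. and Lebl\'e, T. (2024). (Non)-hyperuniformity of perturbed lattices. arXiv:2405.19881.

Erbar, M., Huesmann, M., Jalowy, J. and M\"uller, B. (2023). Optimal transport of stationary point processes: metric structure, gradient flow and convexity of the specific entropy. arXiv:2304.11145.

Goldstein, S. (1979). Maximal coupling. \emph{Z. Wahrsch. Verw. Gebiete} 46, 193--204.

Holroyd, A. E., Pemantle, R., Peres, Y. and Schramm, O. (2009). Poisson matching. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 45, 266--287.

Huesmann, M. and Lebl\'e, T. (2024). The link between hyperuniformity, Coulomb energy, and Wasserstein distance to Lebesgue for two-dimensional point processes. arXiv:2404.18588.

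Janson, S. (1997). \emph{Gaussian Hilbert Spaces}. Cambridge University Press.

Klatt, M. A., Last, G., Lotz, L. and Yogeshwaran, D. (2025). Invariant transports of stationary random measures: asymptotic variance, hyperuniformity, and examples. arXiv:2506.05907.

Koml\'os, J., Major, P. and Tusn\'ady, G. (1975). An approximation of partial sums of independent RV's, and the sample DF. I. \emph{Z. Wahrsch. Verw. Gebiete} 32, 111--131.

Lachi\`eze-Rey, R. and Yogeshwaran, D. (2024). Hyperuniformity and optimal transport of point processes. arXiv:2402.13705.

Lotz, L. and Klatt, M. A. (2026). Persistence of asymptotic variance under transport: from hyperfluctuation to stealthy hyperuniformity. arXiv:2605.22803.

Poinas, A., Delyon, B. and Lavancier, F. (2019). Mixing properties and central limit theorem for associated point processes. \emph{Bernoulli} 25, 1724--1754.

Schuhmacher, D. and Xia, A. (2008). A new metric between distributions of point processes. \emph{Adv. in Appl. Probab.} 40, 651--672. arXiv:0708.2777.

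Sethuraman, S. and Xu, L. (1996). A central limit theorem for reversible exclusion and zero-range particle systems. \emph{Ann. Probab.} 24, 1842--1870.

Sodin, M. and Tsirelson, B. (2006). Random complex zeroes, II. Perturbed lattice. \emph{Israel J. Math.} 152, 105--124.
\par\endgroup

\end{document}
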